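\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\noindent{\it Proof}. }{\hfill$\Box$\par\medskip}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ii}{{\rm i}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{A Deift--Killip theorem for $N$-body Schr\"odinger operators with slowly decaying and non-smooth interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the absolutely continuous spectrum of a system of $N$ quantum particles in $\R^\nu$ whose pair potentials are central and square integrable at infinity as functions of the distance. We assume nothing about the derivatives, signs or sizes of the potentials, or about the bound states of the subsystems. The absolutely continuous spectrum is essentially supported by the whole essential spectrum, and it has infinite multiplicity if $\nu\ge2$. For $N=2$ this is the theorem of Deift and Killip, in which the exponent $2$ is optimal. The result also holds for non-central potentials with some angular regularity.

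The proof takes place at complex energies. A weighted energy identity gives the exponential decay of the resolvent, with its WKB correction, in a cone where the clusters of the lowest threshold are far apart. From this we obtain upper and lower bounds for a scattering amplitude measured at a finite distance, uniformly in that distance. Subharmonicity converts these bounds into a Szeg\H{o} condition for the spectral measure.
\end{abstract}

\section{Introduction}

How slowly a potential may decay without destroying the absolutely continuous (a.c.) spectrum is a basic question of quantum scattering theory \cite{Simon}. There are three main groups of results. Time-dependent and commutator methods \cite{ABG,Derezinski,PSS,SigalSoffer} apply to any number of particles, but they need decay conditions on the derivatives of the long-range part of the potential. One-dimensional methods need no derivatives. They cover potentials of size $O(r^{-\gamma})$ with $\gamma>1/2$ \cite{ChristKiselev,Remling} and, by the theorem of Deift and Killip \cite{DeiftKillip}, all square integrable potentials. Trace inequalities and resolvent estimates at complex energies \cite{Denisov04,LNS,Perelman,Safronov} treat two particles in higher dimension when the potential oscillates or is regular in the angular variables; see the survey \cite{DenisovSurvey}.

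We study here a system of $N$ particles with central pair potentials $v_{ij}(|x_i-x_j|)$ such that
\begin{equation}\label{eq:L2}
 \int_1^\infty |v_{ij}(t)|^2\dd t<\infty .
\end{equation}
Its essential spectrum is a half-line $[\Sigma,\infty)$, and the problem is whether the a.c. spectrum fills this half-line. For $N=2$ it does, by separation of variables and \cite{DeiftKillip}. That is the central case of Simon's $L^2$ conjecture \cite[Problem~8]{Simon}, which Becker and Yang \cite{BeckerYang} have recently disproved for general non-central potentials. For $N\ge3$ the variables do not separate, even for central forces, and the total potential does not decay. To our knowledge the problem has been open for every $N\ge3$, even for potentials of size $O(r^{-\gamma})$ with $\gamma<1$ close to $1$. We answer it affirmatively for all $N$ and in every dimension.

The closest earlier works are \cite{Denisov04,Perelman,Safronov}. Denisov \cite{Denisov04} bounds a spectral density from below by a scattering amplitude, continues the amplitude to complex energies, and uses subharmonicity; a one-dimensional argument of this type is due to Killip \cite{Killip}. Perelman \cite{Perelman} corrects the amplitude by the WKB phase obtained by integrating the potential along rays. In this way she treats potentials in $\R^3$ that are $O(r^{-\gamma})$, $\gamma>1/2$, together with their derivatives in the angles. Safronov \cite{Safronov} assumes only a weighted $L^2$ bound on the gradient of that phase, and obtains a.c. spectrum for almost every coupling constant. We use Denisov's scheme and Perelman's phase, and our hypothesis on the long-range potentials is a pointwise version of Safronov's. These three theorems do not cover $N$-body potentials, which do not decay along the collision planes.

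Several channels have also been treated for operators on a half-line or a strip. Molchanov and Vainberg \cite{MolchanovVainberg} extend the Deift--Killip theorem to matrix potentials. Denisov \cite{Denisov06} shows that a Hilbert--Schmidt coupling to closed channels preserves the a.c. spectrum, which applies to a strip below its second threshold. An $N$-body system, in contrast, has a continuum of open channels above its break-up threshold, and its lowest threshold may involve any number of clusters.

Our argument has three ingredients. First, an exact identity reduces the decay of the resolvent at a complex energy to a lower bound for a \emph{self-adjoint} operator (Proposition~\ref{prop:identity}). The channels that we do not follow then enter only through the fact that there is no essential spectrum below $\Sigma$. Second, we construct a weight that is sharp, up to a bounded factor, in one cone and has room to spare away from that cone (Proposition~\ref{prop:decay}). Finally, we measure the amplitude at a finite distance $R$ and compare it with the spectral measure at the height $1/R$ above the real axis (Theorems~\ref{th:upper} and~\ref{th:lower}). We therefore need no limiting absorption principle, trace formula or truncation of the potentials.

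The particles are distinguishable throughout. We do not construct wave operators, and we make no claim about embedded singular spectrum, which can occur under \eqref{eq:L2} already for $N=2$.

Section~\ref{sec:problem} gives the hypotheses and the main theorem. In Section~\ref{sec:amplitude} we define the amplitude and state the bounds that it satisfies. Section~\ref{sec:estimates} contains the weighted estimates and the proofs of the three theorems. Section~\ref{sec:examples} gives examples and discusses sharpness, and Section~\ref{sec:conclusions} lists some remaining questions.

\section{The $N$-body problem and its spectrum}\label{sec:problem}

\subsection{Hamiltonian and hypotheses}

Consider $N\ge2$ particles in $\R^\nu$, $\nu\ge1$, with masses $m_i>0$. The configuration space
\[
 X=\Big\{x\in(\R^\nu)^N:\ \sum_i m_ix_i=0\Big\},\qquad |x|^2=2\sum_i m_i|x_i|^2,
\]
is Euclidean, of dimension $d=\nu(N-1)$. For a pair $\alpha=\{i,j\}$, let $x^\alpha$ be the orthogonal projection of $x$ on $\{x_i=x_j\}^\perp$. We identify this subspace with $\R^\nu$, so that $x^\alpha$ is a fixed multiple of $x_i-x_j$. The Hamiltonian is
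\begin{equation}\label{eq:H}
 H=-\Delta+\sum_\alpha V_\alpha(x^\alpha)\quad\text{in }L^2(X).
\end{equation}
We assume that $V_\alpha=V_\alpha^{\rm l}+V_\alpha^{\rm s}$, where both terms are real and satisfy the following conditions.
\begin{itemize}
\item[(L)] $V^{\rm l}_\alpha(\xi)=|\xi|^{-1}\xi\cdot\nabla W_\alpha(\xi)$, where $W_\alpha$ is real and Lipschitz, $W_\alpha(0)=0$, and $|\nabla W_\alpha(\xi)|\le b(|\xi|)$. Here $b\in L^2(0,\infty)$ is bounded and tends to zero at infinity.
\item[(S)] For some $t_0>0$ and $q\in L^1(t_0,\infty)$ we have $|V^{\rm s}_\alpha(\xi)|\le q(|\xi|)$ if $|\xi|\ge t_0$. On $|\xi|<t_0$, the function $V_\alpha^{\rm s}$ belongs to $L^p$ for some $p\ge1$ with $p>\nu/2$.
\end{itemize}
We extend $q$ by zero to $t<t_0$.

\emph{Every central potential satisfying \eqref{eq:L2}, with the local integrability in {\rm (S)}, is of this form.} Indeed, choose a positive function $e$ decreasing to zero so slowly that $\int_1^\infty v^2/e<\infty$. Let $v^{\rm l}(t)=v(t)$ if $t\ge1$ and $|v(t)|\le e(t)$, and $v^{\rm l}(t)=0$ otherwise. Then (L) holds with $W(\xi)=\int_0^{|\xi|}v^{\rm l}$, and $|v-v^{\rm l}|\le v^2/e$ on $[1,\infty)$. The hypotheses are invariant under dilations of $\xi$.

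The embedding $H^1\subset L^\infty$ on unit intervals of the rays in $\R^\nu$ gives
\begin{equation}\label{eq:form}
 \int_X q_1(|x^\alpha|)\,|u|^2\le C\|q_1\|_{L^1}\|u\|^2_{H^1(X)}
\end{equation}
for every $q_1\ge0$ that vanishes on $(0,t_0)$. The same bound holds on $\R^\nu$. Approximating by bounded functions of compact support, we see that $|V_\alpha|$ is form compact relative to the Laplacian in $\R^\nu$. Thus \eqref{eq:H} is defined by a closed form $\mathfrak h$ on $H^1(X)$, and
\begin{equation}\label{eq:coercive}
 \|u\|_{H^1(X)}^2\le 2\,\mathfrak h[u]+C\|u\|^2 .
\end{equation}
Norms without a subscript are $L^2$ norms.

\subsection{Absolutely continuous spectrum}

Let $\Sigma$ be the bottom of the essential spectrum of $H$. For $f_1,\dots,f_m\in L^2(X)$, let $\mu=\big(\langle f_j,\mathbf 1_{(\cdot)}(H)f_l\rangle\big)_{j,l=1}^m$ be their matrix spectral measure, and let $\mu'$ be the density of its a.c. part. We prove the next theorem in Section~\ref{sec:proofs}.

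\begin{theorem}\label{th:main}
Assume {\rm (L)} and {\rm (S)}. Let $m$ be any positive integer if $\nu\ge2$, and let $m=1$ if $\nu=1$. For every compact interval $J\subset(\Sigma,\infty)$ there are compactly supported $f_1,\dots,f_m\in L^2(X)$ such that
\begin{equation}\label{eq:szego}
 \int_J\log\det\mu'(\lambda)\dd\lambda>-\infty .
\end{equation}
Consequently, the a.c. spectrum of $H$ is essentially supported by $[\Sigma,\infty)$. If $\nu\ge2$, the a.c. part of $H$ is unitarily equivalent to $\Sigma-\Delta$ in $L^2(\R^\nu)$.
\end{theorem}

\begin{remark}\rm
The interval $J$ may contain thresholds and may lie above the energy of complete break-up. The hypotheses are preserved when each $V_\alpha$ is multiplied by a real constant, so there are no exceptional couplings.
\end{remark}

\section{A scattering amplitude at complex energies}\label{sec:amplitude}

\subsection{The channel, the cone and the phase}

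A partition $a$ of the particles into clusters gives an orthogonal decomposition $X=X_a\oplus X^a$. Here $X_a$ consists of the configurations in which each cluster is collapsed to a point. Let $H^a$ be the operator in $L^2(X^a)$ formed with the pairs that lie inside the clusters, with $H^a=0$ on $\C$ if all clusters are single particles. By the HVZ theorem, $\Sigma$ is the least of the numbers $\inf\spec H^a$ over partitions with at least two clusters. Similarly, the essential spectrum of $H^a$ begins at the least of these numbers over the strict refinements of $a$. The geometric proof in \cite[Ch.~3]{CFKS} applies to form compact pair potentials.

Among the partitions with at least two clusters and $\inf\spec H^a=\Sigma$, fix one with the largest number of clusters. Then $\Sigma$ is a discrete eigenvalue of $H^a$. It has a normalized eigenfunction $\varphi$ that is positive almost everywhere \cite[Sect.~XIII.12]{ReedSimon} and decays exponentially in the $L^2$ sense \cite{CombesThomas}. If $X^a=\{0\}$, then $\varphi=1$.

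From now on we subtract $\Sigma$ from $H$ and $H^a$, so that
\[
 \Sigma=0,\qquad H^a=-\Delta_y+U(y)\ge0,\qquad H^a\varphi=0 .
\]
We write $x=(z,y)\in X_a\oplus X^a$, $n=\dim X_a\ge\nu$, $r=|x|$, $\hat x=x/r$ and $\partial_r=\hat x\cdot\nabla$. Let $\mathcal I$ be the set of pairs that join different clusters. Then
\[
 H=-\Delta+U+I^{\rm l}+I^{\rm s},\qquad
 I^{\rm l}=\sum_{\alpha\in\mathcal I}V^{\rm l}_\alpha(x^\alpha),\quad
 I^{\rm s}=\sum_{\alpha\in\mathcal I}V^{\rm s}_\alpha(x^\alpha).
\]

Choose a unit vector $\omega_0\in X_a$ that places the clusters at distinct points, and put $\Gamma_t=\{x\ne0:|\hat x-\omega_0|<t\}$. By continuity and homogeneity, there are $\varepsilon,c_0>0$ such that $\Gamma:=\Gamma_{4\varepsilon}$ is convex, $z\neq0$ in $\Gamma$, and
\begin{equation}\label{eq:cone}
 |x^\alpha|\ge c_0r,\qquad \frac{z}{|z|}\cdot\nabla|x^\alpha|\ge c_0
 \qquad\text{in }\Gamma,\quad\alpha\in\mathcal I .
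\end{equation}
Define
\[
 \beta(t)=b(t)^2+\Big(\frac1t\int_0^tb\Big)^2+\int_{t-3}^{t+3}q+(1+t)^{-2}.
\]
This function is bounded and tends to zero. It belongs to $L^1(0,\infty)$ by Hardy's inequality. Set
\[
 B(x)=\sum_{\alpha\in\mathcal I}\beta(|x^\alpha|),\qquad
 \Psi(x)=\sum_{\alpha\in\mathcal I}\int_0^{|x^\alpha|}\beta,\qquad
 \Phi(x)=\sum_{\alpha\in\mathcal I}\frac{r}{|x^\alpha|}\,W_\alpha(x^\alpha).
\]
Since $|W_\alpha(\xi)|\le\int_0^{|\xi|}b$, the following relations hold almost everywhere in $\Gamma\cap\{r\ge1\}$:
\begin{subequations}\label{eq:phases}
\begin{gather}
 \partial_r\Phi=I^{\rm l},\qquad |\nabla\Phi|^2+r^{-2}\Phi^2+r^{-2}\le CB,\label{eq:Phi}\\
 0\le\Psi\le C,\qquad \partial_r\Psi\ge c_0B,\qquad|\nabla\Psi|\le B.\label{eq:Psi}
\end{gather}
\end{subequations}
Moreover, $B\to0$ uniformly as $r\to\infty$ in $\Gamma$.

\subsection{Analysis of the amplitude}

Let $K$ be a compact subset of $\{\Re E>0,\ \Im E\ge0\}$, and let $K_+=K\cap\{\Im E>0\}$. For $\Im E>0$ we write
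\[
 E=-s^2,\qquad\sigma=\Re s>0,\qquad S(x)=sr+\frac{\Phi(x)}{2s}\quad(x\in\Gamma).
\]
On $K_+$, the quantities $|s|$ and $\sigma/\Im E$ are bounded above and below by positive constants. Note that
\begin{equation}\label{eq:ReS}
 \Re S=\sigma\Big(r+\frac{\Phi}{2|s|^2}\Big).
\end{equation}

A \emph{profile} is a real smooth function $Y$ on the unit sphere of $X$ with support in $\Gamma_\varepsilon$. For a profile $Y$ and $R\ge1$ put
\[
 g_Y(x)=r^{(1-n)/2}\,Y(\hat x)\,\varphi(y),\qquad \eta_R(r)=\min\{1,(r/R-1)_+\}.
\]
Thus $\eta_R'=R^{-1}$ on $R<r<2R$ and $\eta'_R=0$ elsewhere. Integrating first over $|z|<2R$, we get
\begin{equation}\label{eq:gnorm}
 \int_X\eta_R'\,g_Y^2\le C_Y,\qquad R\ge1 .
\end{equation}
The \emph{amplitude} of $f\in L^2(X)$ at the distance $R$ is
\begin{equation}\label{eq:amplitude}
 A_R(E;f,Y)=\int_X\eta_R'\,g_Y\,e^{S}u,\qquad u=(H-E)^{-1}f .
\end{equation}
It is linear in $f$ and holomorphic in $\Im E>0$. The next two theorems bound it from above and from below, uniformly in $R$. They are also proved in Section~\ref{sec:proofs}.

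\begin{theorem}\label{th:upper}
There is $r_0$, depending on $K$, with the following properties. Let $\Omega=\Gamma_\varepsilon\cap\{r>r_0\}$, let $f\in L^2(X)$ have compact support in $\Omega$, and let $Y$ be a profile. Then, for all $E\in K_+$ and $R\ge r_0$,
\begin{subequations}
\begin{align}
 |A_R(E;f,Y)|&\le C_{f,Y}\,(\Im E)^{-1},\label{eq:upper:a}\\
 |A_R(E;f,Y)|^2&\le C_Y\,\Im E\,\|(H-E)^{-1}f\|^2\qquad\text{if }\ \Im E=1/R.\label{eq:upper:b}
\end{align}
\end{subequations}
\end{theorem}

\begin{theorem}\label{th:lower}
Let $E_0\in K_+$, and let $Y_1,\dots,Y_m$ be profiles whose restrictions to the unit sphere of $X_a$ are orthonormal in $L^2$ (with counting measure if $n=1$). Then there are $f_1,\dots,f_m\in L^2(X)$ with compact support in $\Omega$ such that
\[
 \liminf_{R\to\infty}\,\Big|\det\big(A_R(E_0;f_j,Y_l)\big)_{j,l=1}^m\Big|>0 .
\]
\end{theorem}

\begin{remark}\label{rem:profiles}\rm
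Two comments on these statements.
\begin{enumerate}
\item Profiles as in Theorem~\ref{th:lower} exist for every $m$ if $n\ge2$, and for $m=1$ if $n=1$.
\item The phase $\Phi$ is in general unbounded, so it cannot be omitted from \eqref{eq:amplitude}. The errors that it leaves are quadratic in the long-range potentials. They are dominated by $\partial_r\Psi$, and square integrability is what makes $\Psi$ bounded.
\end{enumerate}
\end{remark}

\section{Weighted estimates and proofs of the theorems}\label{sec:estimates}

In this section $E=-s^2\in K_+$ and $u=(H+s^2)^{-1}f$. Unless stated otherwise, constants may depend on $H$, $K$, the cones and the profiles, but not on $E$, $R$ or $f$. By \eqref{eq:coercive},
\begin{equation}\label{eq:resolvent}
 \|u\|_{H^1(X)}\le C\sigma^{-1}\|f\| .
\end{equation}

\subsection{Preliminaries}

The first result combines the exponential weights of Combes--Thomas and Agmon \cite{Agmon,CombesThomas} with the multiplier $\bar s$. For $h=0$ it is the rotation that makes the Laplace transformed wave equation coercive; see \cite{BambergerHaDuong} and the proof of \cite[Prop.~4.1]{DominguezGanesh}.

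\begin{proposition}\label{prop:identity}
Let $h$ be real, bounded and Lipschitz on $X$, and let $w=e^{sh}u$. Then
\begin{equation}\label{eq:identity}
 \mathfrak h[w]+|s|^2\int_X\big(1-|\nabla h|^2\big)|w|^2
 =\frac1\sigma\,\Re\Big(\bar s\int_Xe^{sh}f\,\overline w\Big).
\end{equation}
\end{proposition}
\begin{proof}
Let $V$ be the total potential of $H$. Test the equation for $u$ with $\bar s\,e^{2\sigma h}\bar u$ and take real parts. Since $\Re(\bar ss^2)=\sigma|s|^2$, the right-hand side of \eqref{eq:identity} equals
\[
 \int_Xe^{2\sigma h}\Big(|\nabla u|^2+2\Re\big(\overline{su}\,\nabla h\cdot\nabla u\big)+(V+|s|^2)|u|^2\Big).
\]
Now use $|\nabla w|^2=e^{2\sigma h}|\nabla u+su\nabla h|^2$.
\end{proof}

Next we record the classical ground state substitution, in a form that allows singular potentials. We regard $\varphi$ as a function on $X$ and put
\[
 \D v=\nabla v-v\,\frac{\nabla\varphi}{\varphi},\qquad\text{so that}\qquad \D(\chi v)=\chi\,\D v+v\nabla\chi .
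\]

\begin{proposition}\label{prop:ground}
For $v\in H^1(X)$ we have $\displaystyle\int_X|\D v|^2\le\int_X\big(|\nabla v|^2+U|v|^2\big)$.
\end{proposition}
\begin{proof}
Let $v\in C_c^\infty(X)$ and $t>0$. Testing $(-\Delta+U)\varphi=0$ with $|v|^2/(\varphi+t)$ gives
\[
 \int_X\Big|\nabla v-v\frac{\nabla\varphi}{\varphi+t}\Big|^2=\int_X\Big(|\nabla v|^2+U\frac{\varphi}{\varphi+t}|v|^2\Big).
\]
Let $t\to0$, using Fatou's lemma on the left and dominated convergence on the right. The general case follows by density and Fatou's lemma.
\end{proof}

On solutions of the equation, the possibly unbounded function $|I^{\rm s}|$ can be replaced by $B$.

\begin{proposition}\label{prop:short}
Let $Z\subset X$ be a measurable set on which $|x^\alpha|\ge t_0$ for all $\alpha\in\mathcal I$, and let $Z'$ be the set of points at distance less than $3$ from $Z$. If $h$ is real and Lipschitz, with $|\nabla h|\le2$ in $Z'$, then
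\[
 \int_Z|I^{\rm s}|\,|e^{sh}u|^2\le C_0\int_{Z'}B\,\big(|e^{sh}u|^2+|e^{sh}f|^2\big),
\]
where $C_0$ does not depend on $Z$ or $h$.
\end{proposition}
\begin{proof}
Let $x_0$ be at distance less than $1$ from $Z$. Let $\chi$ be a translate of a fixed real cut-off function, equal to $1$ on $|x-x_0|<1$ and supported in $|x-x_0|<2$. We have
\[
 \mathfrak h[\chi u]=\Re\int_X\chi^2\bar u\,(f-s^2u)+\|u\nabla\chi\|^2 .
\]
Combine this with \eqref{eq:coercive}, and apply \eqref{eq:form} to $\chi u$ and to the restriction of $q$ to $|t-|x_0^\alpha||<1$. This interval lies in $|t-|x^\alpha||<3$ whenever $|x-x_0|<2$. Hence
\[
 \int_{|x-x_0|<1}q(|x^\alpha|)|u|^2\le C\int_{|x-x_0|<2}\beta(|x^\alpha|)\big(|u|^2+|f|^2\big).
\]
On these balls $e^{2\sigma h}$ is comparable to $e^{2\sigma h(x_0)}$. Multiply by the latter number, integrate in $x_0$, and sum over $\alpha\in\mathcal I$.
\end{proof}

Finally, for every $\theta>0$ there are $r_\theta$ and $C_\theta$ such that
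\begin{equation}\label{eq:persson}
 \mathfrak h[w]\ge-\theta\|w\|^2-C_\theta\int_{r<r_\theta}|w|^2,\qquad w\in H^1(X).
\end{equation}
Indeed, since $\Sigma=0$, we have $H\ge-\theta/2-C\Pi$ for a projection $\Pi$ of finite rank, and $\|\Pi\mathbf 1_{r>t}\|\to0$ as $t\to\infty$.

\subsection{Sharp exponential decay in the cone}

\begin{proposition}\label{prop:decay}
There is $r_0\ge1$ such that $\Re S\ge0$ in $\Omega=\Gamma_\varepsilon\cap\{r>r_0\}$ and the following holds. Let $f\in L^2(X)$ have compact support in $\Omega$, and set
\[
 v=e^Su,\qquad \mathcal N(v)^2=\int_\Omega\Big(|\D v|^2+(B+|I^{\rm s}|)|v|^2\Big).
\]
Then, for all $R\ge r_0$,
\begin{equation}\label{eq:decay}
 \mathcal N(v)^2+\int_\Omega\eta_R'|v|^2\le C\Big(\sigma^{-1}\int_\Omega|e^Sf|\,|v|+\|e^Sf\|^2+\sigma^{-2}\|f\|^2\Big).
\end{equation}
\end{proposition}
\begin{proof}
The assertion about $\Re S$ follows from \eqref{eq:ReS}, because $\Phi=o(r)$ in $\Gamma$.

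\emph{Step 1: the weight.} Let $0\le\zeta\le1$ be smooth and homogeneous of degree zero on $X\setminus\{0\}$, with $\zeta=0$ in $\Gamma_\varepsilon$ and $\zeta=1$ outside $\Gamma_{2\varepsilon}$. Let $j_1,j_2$ be smooth real functions on $X$, homogeneous of degree zero for $r\ge1$, such that
\[
 j_1^2+j_2^2=1,\qquad \supp j_1\subset\Gamma_{3\varepsilon},\qquad j_1=1\ \text{ in }\Gamma_{2\varepsilon}\cap\{r\ge1\}.
\]
For $r>1$, the functions $j_2$, $\nabla j_1$ and $\nabla j_2$ vanish unless $\zeta=1$. With parameters $0<\delta\le1/2$ and $M\ge1$, define
\begin{equation}\label{eq:weight}
 h=r-\delta r\zeta^2+j_1^2\Big(\frac{\Phi}{2|s|^2}-M\Psi\Big)-\eta_R(r).
\end{equation}
This function is Lipschitz and tends to $+\infty$ at infinity. We shall fix $\delta$, then $M$, and then $r_0$. In this proof, $o(1)$ denotes a function that tends to zero as $r\to\infty$ for fixed $M$, uniformly in $E$ and $R$.

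By \eqref{eq:phases}, for $r>1$,
\begin{align*}
 -2\partial_r(h-r)&\ge2\delta\zeta^2-|s|^{-2}j_1^2I^{\rm l}+2Mc_0j_1^2B+2\eta_R',\\
 |\nabla(h-r)|^2&\le C_1\big(\delta^2\zeta^2+j_1^2B\big)+o(1)\big(\zeta^2+j_1^2B+\eta_R'\big),
\end{align*}
where $C_1$ is independent of $\delta$ and $M$. The terms included in the $o(1)$ part are multiples of $(\Phi^2+M^2\Psi^2)|\nabla j_1|^2$, $M^2j_1^4B^2$ and $(\eta_R')^2$. Let $e_K=\min_K|E|$, and fix $\delta$ and $M$ so that
\[
 2C_1\delta\le1,\qquad Mc_0\ge2C_1,\qquad e_KMc_0\ge C_0+1 .
\]
Since $1-|\nabla h|^2=-2\partial_r(h-r)-|\nabla(h-r)|^2$, for large $r_0$ we obtain
\begin{equation}\label{eq:eikonal}
 1-|\nabla h|^2\ge-|s|^{-2}j_1^2I^{\rm l}+\delta\zeta^2+Mc_0j_1^2B+\eta_R'\qquad\text{for }r>r_0-3 .
\end{equation}
After increasing $r_0$, the right-hand side lies in $[-1,1]$ in this region. Hence $|\nabla h|\le2$ there, and \eqref{eq:eikonal} also holds for the bounded weights $h_T=\min\{h,T\}$.

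\emph{Step 2: the energy estimate.} Let $w=e^{sh_T}u$. The IMS localization formula gives
\begin{align*}
 \mathfrak h[w]={}&\int_X\big(|\nabla(j_1w)|^2+U|j_1w|^2\big)+\int_Xj_1^2(I^{\rm l}+I^{\rm s})|w|^2\\
 &+\mathfrak h[j_2w]-\int_X\big(|\nabla j_1|^2+|\nabla j_2|^2\big)|w|^2 .
\end{align*}
Apply Proposition~\ref{prop:ground} to the first term, and \eqref{eq:persson} with $\theta=e_K\delta/4$ to the third. We may assume that $r_0\ge r_\theta$ and that $|\nabla j_1|^2+|\nabla j_2|^2\le\theta\zeta^2$ for $r>r_0$. Insert the result and \eqref{eq:eikonal} in \eqref{eq:identity}. The two terms containing $I^{\rm l}$ cancel on $r>r_0$. The remaining integrals over $r\le r_0$ are $O(\|u\|^2_{H^1(X)})$. Therefore
\begin{multline}\label{eq:energy}
 \|\D(j_1w)\|^2+\int_{r>r_0}\Big(\tfrac12e_K\delta\zeta^2+(C_0+1)j_1^2B+e_K\eta_R'\Big)|w|^2\\
 \le\frac{|s|}{\sigma}\int_X|e^{sh}f|\,|w|+\int_{r>r_0}j_1^2|I^{\rm s}|\,|w|^2+C\|u\|^2_{H^1(X)} .
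\end{multline}

Now use Proposition~\ref{prop:short} with the weight $h_T$ and $Z=\supp j_1\cap\{r>r_0\}$. For large $r_0$ its hypotheses hold and $Z'\subset\Gamma$. In $\Gamma$ we have $B=j_1^2B+j_2^2B\le j_1^2B+o(1)\zeta^2$. Increasing $r_0$ once more, we get
\begin{multline}\label{eq:absorb}
 \int_{r>r_0}j_1^2|I^{\rm s}|\,|w|^2\le\int_{r>r_0}\Big(C_0j_1^2B+\tfrac14e_K\delta\zeta^2\Big)|w|^2\\
 +C\|e^{sh}f\|^2+C\|u\|^2 .
\end{multline}
All these integrals are finite, because $h_T$ is bounded. The first term on the right of \eqref{eq:absorb} can thus be absorbed in \eqref{eq:energy}. The resulting bound, inserted in \eqref{eq:absorb}, also controls the left-hand side of \eqref{eq:absorb}. Since $j_1=1$ in $\Omega$, we conclude with \eqref{eq:resolvent} that
\begin{equation}\label{eq:decay:w}
 \mathcal N(w)^2+\int_\Omega\eta_R'|w|^2\le C\Big(\sigma^{-1}\int_\Omega|e^{sh}f|\,|w|+\|e^{sh}f\|^2+\sigma^{-2}\|f\|^2\Big),
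\end{equation}
uniformly in $T$. On each bounded set $h_T=h$ for large $T$. By Fatou's lemma, \eqref{eq:decay:w} holds for $w=e^{sh}u$.

\emph{Step 3: the holomorphic phase.} In $\Omega$ we have $\zeta=0$ and $j_1=1$. Hence $v=e^\kappa w$, where
\[
 \kappa=S-sh=\ii\,\Im(1/s)\,\Phi+sM\Psi+s\eta_R .
\]
By \eqref{eq:phases} and $\eta_R'\le2/r$, we have $|\Re\kappa|\le C$ and $|\nabla\kappa|^2\le CB$. Since $\D v=e^\kappa(\D w+w\nabla\kappa)$, estimate \eqref{eq:decay:w} implies \eqref{eq:decay}.
\end{proof}

\subsection{Transport of the amplitude}

For $\rho>r_0$ define
\[
 \tau(\rho)^2=\int_{\Omega\cap\{r>\rho\}}(B+|I^{\rm s}|)\,(1+|y|^2)\,\varphi^2\,r^{1-n}.
\]
We claim that
\begin{equation}\label{eq:tau}
 \tau(\rho)\to0\quad\text{as }\rho\to\infty .
\end{equation}
It suffices to show that the integral is finite. Use $r^{1-n}\le|z|^{1-n}$ and polar coordinates $z=t\omega$ in $X_a$. For fixed $\omega$ and $y$, the values $t>0$ with $(t\omega,y)\in\Gamma$ form an interval, on which $\partial_t|x^\alpha|\ge c_0$ by \eqref{eq:cone}. The integral of $(\beta+q)(|x^\alpha|)$ in $t$ is therefore at most $c_0^{-1}\|\beta+q\|_{L^1}$. Since $(1+|y|)\varphi\in L^2(X^a)$, the claim follows.

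\begin{proposition}\label{prop:transport}
Let $f$ and $v$ be as in Proposition~\ref{prop:decay}, and let $Y$ be a profile. For $R\ge\rho>r_0$,
\begin{equation}\label{eq:transport}
 \Big|2s\big(A_R(E;f,Y)-A_\rho(E;f,Y)\big)-\int_X(\eta_\rho-\eta_R)\,g_Y\,e^Sf\Big|\le C\,\tau(\rho)\,\mathcal N(v),
\end{equation}
with $C$ independent of $\rho$.
\end{proposition}
\begin{proof}
Put $\eta=\eta_\rho-\eta_R$, $G=\eta\,r^{(1-n)/2}Y(\hat x)$ and $g=\varphi G=\eta g_Y$. The function $G$ is Lipschitz, has compact support in $\Omega\cap\{r\ge\rho\}$, and satisfies
\begin{equation}\label{eq:G}
 |G|+r|\nabla G|+r^2|\nabla(G/r)|\le Cr^{(1-n)/2}.
\end{equation}
Test the equation for $u$ with $e^Sg\in H^1(X)$, without complex conjugation. By \eqref{eq:Phi},
\[
 \nabla S\cdot\nabla S=s^2+I^{\rm l}+\frac{|\nabla\Phi|^2}{4s^2}.
\]
We therefore obtain $\int_Xg\,e^Sf=T_1+T_2+T_3+sT_4$, where
\begin{align*}
 T_1&=\int_X\big(\nabla v\cdot\nabla g+Uvg\big),&
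 T_2&=\int_X\Big(I^{\rm s}-\frac{|\nabla\Phi|^2}{4s^2}\Big)vg,\\
 T_3&=\frac1{2s}\int_X\nabla\Phi\cdot(g\nabla v-v\nabla g),&
 T_4&=\int_X\hat x\cdot(g\nabla v-v\nabla g).
\end{align*}
Subtracting the equation $(-\Delta+U)\varphi=0$ tested with $Gv$, we find $T_1=\int_X\varphi\,\D v\cdot\nabla G$. Also $g\nabla v-v\nabla g=\varphi\,(G\,\D v-v\nabla G)$. Hence \eqref{eq:Phi}, \eqref{eq:G} and the Cauchy--Schwarz inequality give
\[
 |T_1|+|T_2|+|T_3|\le C\tau(\rho)\mathcal N(v).
\]

In $T_4$ we integrate by parts. Since $\partial_r\varphi=r^{-1}y\cdot\nabla\varphi$,
\[
 T_4=-\int_Xv\Big(2\partial_r+\frac{d-1}{r}\Big)g
 =-2\int_X\eta'g_Yv-\int_X\frac{Gv}{r}\big(2y\cdot\nabla\varphi+(d-n)\varphi\big).
\]
The first term on the right equals $2(A_R-A_\rho)$. Because $d-n=\dim X^a$, an integration by parts in $y$ shows that the second term, with its sign, equals
\[
 \int_X\varphi\,y\cdot\D\Big(\frac{Gv}{r}\Big)=\int_X\varphi\,y\cdot\Big(\frac Gr\,\D v+v\nabla\frac Gr\Big).
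\]
By \eqref{eq:G} and $r^{-2}\le CB$, this is again $O(\tau(\rho)\mathcal N(v))$.
\end{proof}

\subsection{Proofs of Theorems \ref{th:upper}, \ref{th:lower} and \ref{th:main}}\label{sec:proofs}

\subsubsection*{Proof of Theorem \ref{th:upper}}

Take $r_0$ from Proposition~\ref{prop:decay}. For fixed $f$, the function $e^S$ is bounded on $\supp f$, uniformly in $E\in K_+$. By \eqref{eq:resolvent}, the right-hand side of \eqref{eq:decay} is then at most $C_f\sigma^{-2}$. By \eqref{eq:gnorm},
\[
 |A_R(E;f,Y)|^2\le C_Y\int_\Omega\eta_R'\,|e^Su|^2,
\]
and \eqref{eq:upper:a} follows. If $\Im E=1/R$, then $\sigma\le C/R$, so \eqref{eq:ReS} gives $\Re S\le C$ in $\Omega\cap\{r<2R\}$. The last integral is then at most $CR^{-1}\|u\|^2$, which is \eqref{eq:upper:b}. \hfill$\Box$

\subsubsection*{Proof of Theorem \ref{th:lower}}

Fix $E=E_0$, with the corresponding $s$ and $S$, and write $g_j=g_{Y_j}$. Constants may now depend on $E_0$. For a large number $L$, to be chosen below, put
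\[
 f_j=e^{-S}\eta_L'\,g_j,\qquad v_j=e^S(H-E_0)^{-1}f_j .
\]
By \eqref{eq:gnorm}, $\|f_j\|^2\le\|e^Sf_j\|^2\le C/L$. Proposition~\ref{prop:decay} with $R=L$ gives
\[
 \mathcal N(v_j)^2+\int_\Omega\eta_L'|v_j|^2\le C\int_\Omega\eta_L'|g_j|\,|v_j|+C\le C\Big(\int_\Omega\eta_L'|v_j|^2\Big)^{1/2}+C .
\]
Thus $\mathcal N(v_j)\le C$, uniformly in $L$.

Let $\rho>r_0$, $L\ge2\rho$ and $R\ge2L$. Then $\eta_\rho-\eta_R=1$ on $\supp f_j$. By \eqref{eq:amplitude} and \eqref{eq:resolvent}, $|A_\rho(E_0;f_j,Y_l)|\le C_\rho\|f_j\|$. Proposition~\ref{prop:transport} now yields
\begin{equation}\label{eq:nearidentity}
 \Big|2sA_R(E_0;f_j,Y_l)-\int_X\eta_L'\,g_jg_l\Big|\le C\tau(\rho)+C_\rho L^{-1/2}.
\end{equation}
The substitution $z=Lz'$ and dominated convergence show that
\[
 \lim_{L\to\infty}\int_X\eta_L'\,g_jg_l=\int_{1<|z'|<2}|z'|^{1-n}\,(Y_jY_l)\big(z'/|z'|\big)\dd z'=\delta_{jl}.
\]
Choose first $\rho$, using \eqref{eq:tau}, and then $L$. By \eqref{eq:nearidentity} we can arrange that, for all $R\ge2L$, the matrix $\big(2sA_R(E_0;f_j,Y_l)\big)$ is within $1/2$ of the identity in operator norm. Its determinant then has modulus at least $2^{-m}$. \hfill$\Box$

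\subsubsection*{Proof of Theorem \ref{th:main}}

Let $J'\subset(0,\infty)$ be a compact interval containing $J$ in its interior, and let $D$ be the open upper half-disc with diameter $J'$. Put $K=\overline D+\ii[0,1]$ and fix $E_0\in D$. Take $Y_1,\dots,Y_m$ as in Remark~\ref{rem:profiles} and $f_1,\dots,f_m$ from Theorem~\ref{th:lower}. These functions stay fixed as $E$ varies. Define
\[
 F_R(E)=\det\big(A_R(E;f_j,Y_l)\big)_{j,l=1}^m,\qquad
 P(E)=\int_\R\frac{\Im E}{|\lambda-E|^2}\dd\mu(\lambda).
\]
By \eqref{eq:upper:a},
\begin{equation}\label{eq:Fupper}
 |F_R(E)|\le C(\Im E)^{-m},\qquad E\in K_+ .
\end{equation}
In particular the $F_R$ are equicontinuous near $E_0$. Theorem~\ref{th:lower} therefore gives $|F_R(E_0+\ii/R)|\ge c>0$ for all large $R$.

For $k\in\C^m$ and $f=\sum_jk_jf_j$ we have $\Im E\,\|(H-E)^{-1}f\|^2=k^*P(E)k$. Apply \eqref{eq:upper:b} to this $f$, sum over the $m$ profiles, and take determinants of the two Hermitian forms in $k$. This gives
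\begin{equation}\label{eq:Fbase}
 |F_R(\lambda+\ii/R)|^2\le C\det P(\lambda+\ii/R),\qquad\lambda\in J' .
\end{equation}

Let $\varpi$ be the harmonic measure of $D$ at $E_0$. Its density with respect to arc length is bounded on $\partial D$ and bounded below on $J$. Since $F_R(\cdot+\ii/R)$ is holomorphic near $\overline D$,
\[
 \log c\le\int_{\partial D}\log|F_R(E+\ii/R)|\dd\varpi(E).
\]
By \eqref{eq:Fupper}, the integral over the circular arc is bounded above uniformly in $R$, because $\log\Im E$ is integrable there. Hence \eqref{eq:Fbase} implies
\begin{equation}\label{eq:entropy}
 \int_{J'}\log\det P(\lambda+\ii/R)\dd\varpi(\lambda)\ge-C
\end{equation}
for all large $R$.

As $R\to\infty$, we have $P(\lambda+\ii/R)\to\pi\mu'(\lambda)$ for almost every $\lambda$. The positive parts of the integrands in \eqref{eq:entropy} are uniformly integrable, since
\[
 (\log^+\det P)^2\le m^2\tr P,\qquad\int_\R\tr P(\lambda+\ii/R)\dd\lambda=\pi\sum_j\|f_j\|^2 .
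\]
Applying Fatou's lemma to the negative parts, we conclude that $\log\det\mu'$ is integrable on $J'$ with respect to $\varpi$. This proves \eqref{eq:szego}.

In particular, $\mu'(\lambda)$ has rank $m$ for almost every $\lambda\in J$. The a.c. part of $H$ thus has multiplicity at least $m$ almost everywhere in $J$. The interval $J$ is arbitrary, and so is $m$ if $\nu\ge2$. The spectrum below $\Sigma$ is discrete. The remaining assertions follow, since an a.c. self-adjoint operator is determined up to unitary equivalence by its multiplicity function. \hfill$\Box$

\section{Examples and sharpness}\label{sec:examples}

\paragraph{Central forces.}
In $\R^3$, Theorem~\ref{th:main} applies to
\[
 v_{ij}(t)=\frac{e_ie_j}{t}+\frac{p_{ij}(t)}{(1+t)^{\gamma}},\qquad\gamma>\tfrac12,
\]
for arbitrary charges $e_i$ and arbitrary bounded measurable real functions $p_{ij}$. These functions may oscillate at any rate, or be any realization of a bounded random process.

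\paragraph{Non-central forces.}
Suppose that $V(t\omega)$ is Lipschitz in the unit vector $\omega$ and that
\[
 |V(t\omega)|+|\nabla_\omega V(t\omega)|\le b_0(t),
\]
where $b_0\in L^2(0,\infty)$ is bounded and tends to zero. Then (L) holds with $W(t\omega)=\int_0^tV(t'\omega)\dd t'$ and $b(t)=b_0(t)+t^{-1}\int_0^tb_0$. The case $N=2$, $\nu=3$, $b_0(t)=C(1+t)^{-\gamma}$ with $\gamma>1/2$ is Perelman's theorem \cite{Perelman}.

\paragraph{Sharpness.}
The exponent $2$ in \eqref{eq:L2} cannot be increased, already for $N=2$. On the half-line there are sparse potentials that belong to $L^p$ for every $p>2$ and have no a.c. spectrum \cite{KLS}. If one of them is used as a central potential, no partial wave has a.c. spectrum, since the centrifugal term is integrable at infinity. Nor can our hypotheses be replaced by Simon's condition $\int V_\alpha^2\,|\xi|^{1-\nu}\dd\xi<\infty$ when $\nu\ge2$, in view of \cite{BeckerYang}.

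\section{Conclusions}\label{sec:conclusions}

The Deift--Killip theorem holds for any number of particles: central pair potentials that are square integrable in the distance leave a.c. spectrum at almost every energy above the lowest threshold. The proof follows a single channel, that of the lowest threshold, and it does so at complex energies only. There the identity \eqref{eq:identity} controls all other channels at once.

Two questions are not settled here. For fermions the relevant cluster states may change sign and be degenerate, so Proposition~\ref{prop:ground} would need a substitute. It would also be interesting to know whether each higher threshold carries a.c. states of its own. Our weight is adapted to the fastest channel and does not detect the slower ones.

\end{document}
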